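# A 0.59-Competitive Algorithm for Online Stochastic Matching with Edge Arrivals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edges of a known bipartite multigraph arrive in an unknown adversarial order, and each is realized independently with a known probability. Gravin, Tang and Wang gave a 0.503-competitive online matching algorithm for this problem and showed that no algorithm beats 2/3. We give a polynomial-time 0.59-competitive algorithm, which closes more than half of the gap.

## 1. Introduction

We use the model of Gravin, Tang and Wang [7]. A bipartite multigraph $G=(L\cup R,E)$ on $n$ vertices and probabilities $(p_e)_{e\in E}$ are known in advance. Each edge $e$ is realized independently with probability $p_e$. The edges arrive in a fixed order that the algorithm does not know.

When an edge arrives, the algorithm learns whether it is realized. If it is, the algorithm decides irrevocably whether to add it to its matching. Write ALG for the expected size of that matching, and OPT for the expected size of a maximum matching of the realized graph.

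**Previous results.** Greedy is 1/2-competitive, and without stochastic information this is optimal [6]. In the stochastic model, [7] proved:

- a ratio of 0.503 on all bipartite instances;
- a ratio of 0.552 on instances that can be pruned to a log-normalized 2-regular graph;
- an upper bound of 2/3 for every algorithm.

To my knowledge these bounds have not been improved, and the November 2026 paper [3] still reports 0.503. For the edge-weighted problem, the ratio obtained in [1] is $(3-\sqrt5)/2\approx0.382$. Recent results for random-order [3] and i.i.d. [2] edge arrivals do not apply to adversarial orders.

**Theorem.** There is a randomized polynomial-time online algorithm such that, for every bipartite multigraph, all probabilities $(p_e)$ and every arrival order,
$$\mathrm{ALG}\ge 0.59\cdot\mathrm{OPT}.$$

This also exceeds the ratio 0.552 known for the 2-regular special case. The algorithm is not of the prune-and-greedy form studied in [7], since it keeps track of which edges have yet to arrive. Whether 2/3 is attainable remains open.

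**Method and credit.** The proof has three parts.

1. **Rounding (Section 2).** The algorithm maintains a virtual matching with a Gibbs distribution. This idea, together with the use of maximum entropy and a correlation inequality, comes from the simulate-then-replace scheme of Aminian, Niazadeh and Nuti [1]. The new step is to resample all future edges at both endpoints of the arriving edge, using larger activities than their scheme permits. We bound the resulting loss vertex by vertex.
2. **A bound on OPT (Section 3).** The analysis in [7] uses the linear program of [5]. We instead prove an inequality resembling the Karp–Sipser formula [10] that holds for every instance. Its proof is an interpolation in the spirit of [4, 11].
3. **Prices (Sections 4 and 5).** An equilibrium of vertex prices determines both a fractional matching to round and the parameters in the bound on OPT. Convexity reduces the final comparison to a short table.

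**Notation.** We delete edges with $p_e=0$. We also assume $p_e<1$, which is justified in Section 5. As in [7], put $w_e=-\ln(1-p_e)$. For $u\in L$ and $v\in R$, let $w_{uv}=w_{vu}$ be the sum of $w_e$ over the edges joining them. Sums over $uv$ range over such pairs. We write $z_+=\max(z,0)$.

## 2. Online rounding

Given activities $\lambda_e\ge0$, the *Gibbs distribution* on matchings is
$$\mu(M)=\frac1Z\prod_{e\in M}\lambda_e ,$$
where $Z$ is the total weight of all matchings. A vertex is *free* if $M$ does not cover it. For $B\ge1$, define the convex function
$$d(B)=\int_1^\infty\Big(1-\frac{\sqrt s}{B}\Big)_+\,ds=\frac{B^2}{3}-1+\frac{2}{3B}.$$

**Lemma 1.** Suppose $B_u\ge1$ for every vertex $u$, and $\lambda_e\le B_uB_vw_e$ for every edge $e=uv$. Then there is an online algorithm that, for every arrival order, satisfies
$$\mathrm{ALG}\ge \mathbf E_\mu|M|-\sum_u\mu(u\text{ is free})\,d(B_u).$$

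*Proof.* The algorithm starts by sampling a virtual matching $M\sim\mu$. When $e=uv$ arrives, it proceeds as follows.

1. If $M$ contains an earlier edge touching $u$ or $v$, reject $e$ and leave $M$ unchanged.
2. Otherwise, let $N$ consist of $e$ and all edges touching $u$ or $v$ that have not yet arrived. Resample $M\cap N$ from $\mu$ conditioned on $M\setminus N$.
3. Accept $e$ if it is realized and belongs to the new $M$.

The resampling is coupled with the realization of $e$. Let $q$ be the conditional probability that $e\in M$. Put $e$ in $M$ with probability $\min(1,q/p_e)$ if it is realized, and with probability $(q-p_e)_+/(1-p_e)$ if it is not. Then sample the rest of $M\cap N$ from its conditional distribution. The realization of $e$ is independent of the previous state, so $e$ is included with probability exactly $q$.

The test in step 1 depends only on $M\setminus N$. Hence every step preserves the distribution $\mu$. An edge is never resampled after its own step, so the accepted edges are exactly the realized edges of the final $M$. Call the other edges of the final $M$ *fake*. It remains to bound their expected number.

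Fix $e=uv$ and a matching $M'$ in which $u$ and $v$ are free. These matchings are exactly the possible values of $M\setminus N$ in step 2. Let $J$ be the total weight of the subsets of $N\setminus\{e\}$ that can be added to $M'$, including the empty set. Then
$$\Pr[M\setminus N=M']=\mu(M')(J+\lambda_e),\qquad q=\frac{\lambda_e}{J+\lambda_e}.$$
Given this event, $e$ is fake with probability $(q-p_e)_+$. Therefore
$$\Pr[e\text{ is fake}]=\sum_{M':\,u,v\text{ free}}\mu(M')\,\big(\lambda_e-p_e(J+\lambda_e)\big)_+. \tag{1}$$

Put $\beta=B_uB_v$. Since $1-p_e\le\exp(-\lambda_e/\beta)$,
$$
\begin{aligned}
\lambda_e-p_e(J+\lambda_e)&\le (J+\lambda_e)\exp(-\lambda_e/\beta)-J\\
&=\int_0^{\lambda_e}\exp(-s/\beta)\Big(1-\frac{J+s}{\beta}\Big)ds
\ \le\int_0^{\lambda_e}\Big(1-\frac{J+s}{\beta}\Big)_+ds.
\end{aligned}
$$

Let $S_u(e)$ be the total activity of the edges at $u$ that arrive after $e$ and whose other endpoint is free in $M'$. Each such edge can be added to $M'$ on its own, so $J\ge1+S_u(e)$. The same holds at $v$, and hence
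$$J+s\ge\sqrt{1+S_u(e)+s}\,\sqrt{1+S_v(e)+s}.$$
For $\alpha,\gamma\ge0$ we have $(1-\alpha\gamma)_+\le(1-\alpha)_++(1-\gamma)_+$. Thus the positive part in (1) is at most
$$\sum_{z\in\{u,v\}}\ \int_{1+S_z(e)}^{1+S_z(e)+\lambda_e}\Big(1-\frac{\sqrt s}{B_z}\Big)_+ds.$$

Now fix $M'$ and a free vertex $u$. Let $e$ range over the edges at $u$ whose other endpoint is free. The intervals $(1+S_u(e),\,1+S_u(e)+\lambda_e)$ are disjoint, so the integrals belonging to $u$ sum to at most $d(B_u)$. Summing (1) over all edges proves the lemma. ∎

For numbers $m_{uv}$ indexed by pairs, write $m_u=\sum_v m_{uv}$.

**Lemma 2.** Suppose $m_{uv}\ge0$, $m_u<1$ and $B_u\ge1$, and that every pair satisfies
$$m_{uv}(1-m_{uv})\le B_uB_v(1-m_u)(1-m_v)\,w_{uv}. \tag{2}$$
Then there is an online algorithm with
$$\mathrm{ALG}\ge\sum_{uv}m_{uv}-\sum_u(1-m_u)\,d(B_u).$$

*Proof.* Consider the simple graph of pairs with $m_{uv}>0$. It is bipartite, so $m$ lies in the interior of its matching polytope. The convex function
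$$F(z)=\ln Z(\exp z)-\sum_{uv}m_{uv}z_{uv}$$
therefore tends to infinity as $|z|\to\infty$, and attains its minimum. Its gradient vanishes there. So the activities $\lambda_{uv}=\exp z_{uv}$ give a Gibbs distribution with marginals $m_{uv}$.

We use the following inequality of Heilmann and Lieb [8]. For a bipartite graph $H$ with activities, and vertices $u\in L$, $v\in R$,
$$Z(H-u)\,Z(H-v)\le Z(H)\,Z(H-u-v). \tag{3}$$
To prove it, take a matching $M_1$ missing $u$ and a matching $M_2$ missing $v$. The component of $u$ in $M_1\triangle M_2$ is a path, possibly trivial. It enters $R$ only through edges of $M_2$, so it avoids $v$. Exchanging the two matchings along this path makes $M_2$ miss both $u$ and $v$. This map is injective and preserves the product of weights, which gives (3).

Apply (3) to our graph with the edge $uv$ removed. There
$$Z(H)=(1-m_{uv})Z,\qquad \lambda_{uv}Z(H-u-v)=m_{uv}Z,$$
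$$Z(H-u)=(1-m_u)Z,\qquad Z(H-v)=(1-m_v)Z.$$
Together with (2), this gives
$$\lambda_{uv}\le\frac{m_{uv}(1-m_{uv})}{(1-m_u)(1-m_v)}\le B_uB_vw_{uv}. \tag{4}$$
Split $\lambda_{uv}$ among the parallel edges in proportion to $w_e$. This preserves the pair marginals, and Lemma 1 applies. ∎

## 3. An upper bound on OPT

For $\theta\ge0$, define
$$\ell(\theta)=\sup_{W\ge0}\{1-\exp(-W)-\theta W\},\qquad
c(\theta)=\sup_{W\ge0}\{(1-\theta W/3)_+^3-\exp(-W)\}.$$
Both functions are convex, being suprema of convex functions. Both equal 1 at $\theta=0$ and vanish for $\theta\ge1$. For $0<\theta\le1$ we have $\ell(\theta)=1-\theta+\theta\ln\theta$.

**Lemma 3.** Let $(S,T)$ be either $(L,R)$ or $(R,L)$. Give every vertex a number $\theta\ge0$, with $\theta_v=0$ or $\theta_v\ge1/8$ for each $v\in T$. Let $y_{uv}\ge0$ satisfy
$$\frac{\theta_uw_{uv}}3\le1-\exp\Big(-\frac{\theta_uy_{uv}}3\Big) \tag{5}$$
whenever $u\in S$, $v\in T$ and $\theta_u\theta_v>0$. Then
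$$\mathrm{OPT}\le\sum_{u\in S}c(\theta_u)+\sum_{v\in T}\ell(\theta_v)+\sum_{uv}\theta_u\theta_vy_{uv}. \tag{6}$$

*Proof.* Deleting a vertex lowers the maximum matching size by at most $1=c(0)=\ell(0)$. So we may assume that every $\theta$ is positive. Then (5) implies $y_{uv}\ge w_{uv}$. For $u\in S$, put $W_u=\sum_vw_{uv}$.

*Step 1: we may assume $\theta_uW_u\le3$ for all $u\in S$.* If this fails at $u$, replace $\theta_u$ by $r\theta_u$, where $r=3/(\theta_uW_u)<1$. Condition (5) is preserved, by concavity of $1-\exp(-z)$.

Since $z\exp(-z)\le3/8$ for all $z\ge0$,
$$\exp(-rW)-\exp(-W)=\int_r^1W\exp(-sW)\,ds\le\tfrac38\ln(1/r).$$
By the definition of $c$, it follows that $c(r\theta_u)\le c(\theta_u)+\frac38\ln(1/r)$. Meanwhile the last sum in (6) decreases by at least
$$\frac{(1-r)\theta_uW_u}{8}=\tfrac38(1/r-1)\ge\tfrac38\ln(1/r).$$
So the right side of (6) does not increase.

*Step 2: interpolation.* Replace the vertices $u\in S$, one at a time, by three new vertices each. Every new vertex independently chooses at most one neighbor, choosing $v\in T$ with probability $\theta_uw_{uv}/3$. Step 1 ensures that these probabilities sum to at most 1.

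Consider one replacement, and condition on the rest of the current random graph. Call it $H$. It is independent of the edges at $u$ and of the three new vertices. Let $D\subseteq T$ be the set of vertices missed by some maximum matching of $H$, and put $W=\sum_{v\in D}w_{uv}$.

Adding a vertex on the $S$ side raises the maximum matching size by one exactly when that vertex has a neighbor in $D$. Thus $u$ contributes $1-\exp(-W)$ in expectation. Its three replacements together contribute at least $1-(1-\theta_uW/3)^3$. The replacement therefore lowers the expected maximum matching size by at most $c(\theta_u)$.

*Step 3: the final graph.* After all replacements, every vertex outside $T$ has degree at most one. So the maximum matching size is the number of non-isolated vertices of $T$. By (5), a vertex $v\in T$ is non-isolated with probability
$$1-\prod_u\Big(1-\frac{\theta_uw_{uv}}3\Big)^3\le1-\exp\Big(-\sum_u\theta_uy_{uv}\Big)\le\ell(\theta_v)+\theta_v\sum_u\theta_uy_{uv}.$$
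Summing over $v$ proves (6). ∎

## 4. Vertex types

Fix $\Gamma=0.591$. A *type* is a point $(x,a,A,f_1,f_2)$ on the polygonal path through rows $0,\dots,13$ of Table 1. Informally, $x$ is the price of a vertex, $a$ is its target probability of being free, and $A/a$ is its parameter $B$.

Along the path, $x$ is nondecreasing, while $a$ and $A$ are nonincreasing. Every type satisfies
$$a\ge\tfrac18,\qquad A\ge\tfrac16,\qquad 1\le A/a\le\tfrac43,\qquad f_1,f_2\le1.$$

Let $t$ be uniform on $[0.31,0.69]$. Split this interval at $0.405$, $0.5$ and $0.595$ into four equal parts $I_1,\dots,I_4$, from left to right. Set $f_3=1.25$ and $f_4=1.6$. The *profile* of a type is
$$f(t)=\begin{cases}f_i&\text{if }t\in I_i\text{ and }t>x,\\ 0&\text{if }t\le x.\end{cases}$$
The *cost* $C$ and *rounding loss* $D$ of a type are
$$C=\mathbf E\big[c(Af(t))\,\mathbf 1_{t<1/2}+\ell(Af(t))\,\mathbf 1_{t>1/2}\big],\qquad
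D=a\,d(A/a)=\frac{(A-a)^2(A+2a)}{3aA}.$$

**Table 1.** The four summands in the column for $4C$ correspond to $I_1,\dots,I_4$.

| Row | $x$ | $a$ | $A$ | $f_1$ | $f_2$ | $4C\le$ | $D\le$ | $\Gamma C+D\le$ | $x(1-a)\ge$ |
|---|---|---|---|---|---|---|---|---|---|
| 0 | 0 | 1 | 1 | 1 | 1 | 0 | 0 | 0 | 0 |
| 1 | .07 | 1 | 1 | 1 | 1 | 0 | 0 | 0 | 0 |
| 2 | .07 | .75 | .8 | 1 | 1 | .0453+.0453+0+0 | .0032 | .0166 | .0175 |
| 3 | .176 | .75 | .8 | .7 | .85 | .1705+.0997+0+0 | .0032 | .0432 | .0440 |
| 4 | .176 | .58 | .64 | .7 | .85 | .2528+.1812+.0215+0 | .0059 | .0733 | .0739 |
| 5 | .31 | .58 | .64 | .4 | .512 | .4432+.3631+.0215+0 | .0059 | .1283 | .1302 |
| 6 | .31 | .34 | .4 | .4 | .512 | .5783+.5112+.1535+.0744 | .0096 | .2043 | .2046 |
| 7 | .405 | .34 | .4 | .4 | .512 | 1+.5112+.1535+.0744 | .0096 | .2666 | .2673 |
| 8 | .405 | .29 | .35 | .4 | .512 | 1+.5488+.2009+.1154 | .0110 | .2866 | .2875 |
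| 9 | .5 | .29 | .35 | .4 | .512 | 1+1+.2009+.1154 | .0110 | .3533 | .3550 |
| 10 | .5 | 1/8 | 1/6 | .4 | .512 | 1+1+.4649+.3809 | .0116 | .4321 | .4375 |
| 11 | .595 | 1/8 | 1/6 | .4 | .512 | 1+1+1+.3809 | .0116 | .5112 | .5206 |
| 12 | .69 | 1/8 | 1/6 | .4 | .512 | 4 | .0116 | .6026 | .6037 |
| 13 | 2 | 1/8 | 1/6 | .4 | .512 | 4 | .0116 | .6026 | 1.75 |

The values of $\ell$ and $D$ come from their closed forms. Each bound on $c$ can be checked with one logarithm, as follows.

For $0<\theta<1$, substituting $z=1-\theta W/3$ gives
$$c(\theta)=\max_{0\le z\le1}\big\{z^3-\exp(-3(1-z)/\theta)\big\}.$$
The expression is negative at $z=0$. At $z=1$ it vanishes and has negative derivative. So the maximum is positive and is attained at an interior point $z$. The derivative vanishes there, which gives
$$Q(z):=\ln(\theta z^2)+3(1-z)/\theta=0,\qquad c(\theta)=z^2(z-\theta).$$
In particular $z>\theta$. The function $Q$ is strictly decreasing on $[\theta,1]$. Hence any $\bar z\in[\theta,1]$ with $Q(\bar z)\le0$ certifies that $c(\theta)\le\bar z^2(\bar z-\theta)$. Table 2 lists such a $\bar z$ for every value used above.

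**Table 2.**

| $\theta$ | .16 | .1792 | .2048 | .256 | .32768 | .448 | .544 | .56 | .68 | .8 |
|---|---|---|---|---|---|---|---|---|---|---|
| $\bar z$ | .890 | .883 | .874 | .858 | .841 | .822 | .816 | .816 | .826 | .861 |
| $c(\theta)\le$ | .5783 | .5488 | .5112 | .4432 | .3631 | .2528 | .1812 | .1705 | .0997 | .0453 |

**Lemma 4.**

(a) Every type satisfies $\Gamma C+D\le x(1-a)$.

(b) Any two types, with prices $x,x'$ and profiles $f,f'$, satisfy
$$\Gamma\,\mathbf E[f(t)f'(1-t)]\le(1-x-x')_+.$$

*Proof.* (a) Table 1 verifies the inequality at the rows. It therefore suffices to show that $\Gamma C+D-x(1-a)$ is convex on each segment of the path. There are three kinds of segment.

- Only $(a,A)$ varies. Then $C$ is convex in $A$. Also $D$ is jointly convex in $(a,A)$, being the perspective of the convex function $d$.
- The pair $(a,A)$ is fixed and $x\le0.31$. Then $C$ is a convex function of $(f_1,f_2)$.
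- The pair $(a,A)$ is fixed and $x\ge0.31$. Then only $x$ varies, and it stays within one $I_i$ or above $0.69$. So $C$ is affine in $x$.

In every case $x(1-a)$ is affine along the segment, which proves (a).

(b) If $x\ge0.69$ or $x'\ge0.69$, the left side is zero. Assume otherwise, and put $\hat x=\max(x,0.31)$ and $\hat x'=\max(x',0.31)$.

Let $j(t)$ take the values $0.4,\ 0.512,\ 1.25,\ 1.6$ on $I_1,\dots,I_4$. Then $j(t)j(1-t)=0.64$ almost everywhere. Write
$$f(t)=j(t)\mathbf 1_{t>x}+g(t).$$
Here $g\ge0$, and $g$ vanishes for $t>1/2$. We claim that
$$\Gamma\,\mathbf E[g(t)j(1-t)]=\frac\Gamma4\,(1.6f_1+1.25f_2-1.28)\le\hat x-x. \tag{7}$$
Both sides are affine on each segment, so it is enough to check the rows.

- In rows 0–2, the left side is below $0.232$ and the right side is at least $0.24$.
- In rows 3–4, the left side is below $0.1334$ and the right side is $0.134$.
- In the other rows, both sides vanish.

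Decompose $f'$ in the same way. We have $g(t)g'(1-t)=0$ almost everywhere, and
$$\Pr[x<t<1-x']=(1-\hat x-\hat x')_+/0.38.$$
Since $0.64\,\Gamma<0.38$, inequality (7) gives
$$\Gamma\,\mathbf E[f(t)f'(1-t)]\le(1-\hat x-\hat x')_++(\hat x-x)+(\hat x'-x').$$
If $x,x'\ge0.31$, the right side is $(1-x-x')_+$. Otherwise $\hat x+\hat x'\le1$, and the right side is $1-x-x'$. ∎

## 5. The competitive ratio

Let $P=\sum_ep_e$, so that $\mathrm{OPT}\le P$. If $P\le1$, accepting the first realized edge earns at least $1-\exp(-P)\ge0.63\,P$, and we are done. So assume $P>1$, which implies $\mathrm{OPT}>1/2$.

Let $\varepsilon\in(0,1)$ be a small parameter. By randomly discarding realized edges, we may assume $p_e\le1-\varepsilon$ for every edge. This lowers OPT by at most $\varepsilon|E|$.

### 5.1 Assigning types

Parametrize the path of types by $\sigma\in[0,13]$, linearly between consecutive rows. Define
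$$\varphi(z)=\begin{cases}-\tfrac12\ln(1-2z)&\text{if }0\le z<1/2,\\ \infty&\text{if }z\ge1/2.\end{cases}$$
Given a type $\sigma_u$ for every vertex $u$, set
$$m_{uv}=\min\Big\{1,\ \varphi(A_uA_vw_{uv}),\ \frac{(1+\varepsilon-x_u-x_v)_+}{\varepsilon}\Big\}. \tag{8}$$

**Lemma 5.** In time polynomial in the size of $G$ and $1/\varepsilon$, one can choose types so that every vertex satisfies
$$1-a_u-\varepsilon\le m_u\le1-a_u. \tag{9}$$

*Proof.* Put $\Delta_u=m_u-(1-a_u)$. This quantity depends only on $\sigma_u$ and the types on the opposite side, and it is nonincreasing in each of them. It is nonnegative at $\sigma_u=0$ and negative at $\sigma_u=13$.

The function $\min(1,\varphi)$ is Lipschitz. If $w_{uv}\ge18$, the middle term of (8) is always infinite. It follows that $\Delta_u$ is $O(n/\varepsilon)$-Lipschitz in $\sigma_u$. Choose a grid on $[0,13]$ with $O(n/\varepsilon^2)$ points, including both endpoints, so that $\Delta_u$ changes by at most $\varepsilon$ between consecutive points.

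The *response* of $u$ is the least grid point at which $\Delta_u\le0$. At this point (9) holds. Responses are nonincreasing in the types on the opposite side.

Start with $\sigma_v=0$ for all $v\in R$. Alternately replace all types in $L$, and then all types in $R$, by their responses. A composition of two nonincreasing maps is nondecreasing, so the types in $R$ never decrease. The process therefore stabilizes within $O(n^2/\varepsilon^2)$ rounds. At that point (9) holds at every vertex. ∎

Fix these types. We bound ALG from below and OPT from above in terms of the same quantity.

### 5.2 Lower bound on ALG

Put $B_u=A_u/a_u$. By (9), $1-m_u\ge a_u\ge1/8$. Using $\exp(-2z)\le1-2z+2z^2$ for $z\ge0$, and then (8), we obtain
$$m_{uv}(1-m_{uv})\le\frac{1-\exp(-2m_{uv})}2\le A_uA_vw_{uv}\le B_uB_v(1-m_u)(1-m_v)\,w_{uv}.$$
So (2) holds, and we run the algorithm of Lemma 2. Since $1-m_u\le a_u+\varepsilon$ and $d(B_u)\le d(4/3)<1$,
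$$\mathrm{ALG}\ge\sum_{uv}m_{uv}-\sum_uD_u-\varepsilon n. \tag{10}$$

### 5.3 Upper bound on OPT

Write $f_u(\cdot)$ for the profile of vertex $u$. Fix $t\in[0.31,0.69]$ with $t\ne1/2$, and put
$$\theta_u=A_uf_u(t)\ \ (u\in L),\qquad \theta_v=A_vf_v(1-t)\ \ (v\in R),\qquad y_{uv}=\frac{m_{uv}}{A_uA_v}.$$
Let $(S,T)=(L,R)$ if $t<1/2$, and $(S,T)=(R,L)$ otherwise. Thus profiles are evaluated below $1/2$ on $S$ and above $1/2$ on $T$.

We check the hypotheses of Lemma 3. Each $v\in T$ has $\theta_v=0$ or $\theta_v\ge1.25/6>1/8$.

Now let $u\in S$ and $v\in T$ have $\theta_u\theta_v>0$. Then $x_u+x_v<1$, so the third term of (8) exceeds 1. Also $m_{uv}\le7/8$ by (9). Hence the minimum in (8) is attained by the middle term, that is,
$$2A_uA_vw_{uv}=1-\exp(-2m_{uv}).$$
Since $\theta_u\le A_u$ and $A_v\ge1/6$, the number $\rho=\theta_u/(6A_uA_v)$ is at most 1. By concavity,
$$\frac{\theta_uw_{uv}}3=\rho\big(1-\exp(-2m_{uv})\big)\le1-\exp(-2\rho\, m_{uv})=1-\exp\Big(-\frac{\theta_uy_{uv}}3\Big).$$
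This is (5).

Apply Lemma 3 and average over $t$. Since $1-t$ has the same distribution as $t$,
$$\mathrm{OPT}\le\sum_uC_u+\sum_{uv}m_{uv}\,\mathbf E[f_u(t)f_v(1-t)].$$
Multiply by $\Gamma$, and use Lemma 4, inequality (9) and $x_u\le2$:
$$
\begin{aligned}
\Gamma\cdot\mathrm{OPT}&\le\sum_ux_u(m_u+\varepsilon)-\sum_uD_u+\sum_{uv}m_{uv}(1-x_u-x_v)_+\\
&\le\sum_{uv}m_{uv}\max(1,\,x_u+x_v)-\sum_uD_u+2\varepsilon n.
\end{aligned}
$$
By (8), $m_{uv}>0$ implies $x_u+x_v<1+\varepsilon$. Since $\sum_{uv}m_{uv}\le n$, we conclude that
$$\Gamma\cdot\mathrm{OPT}\le\sum_{uv}m_{uv}-\sum_uD_u+3\varepsilon n. \tag{11}$$

### 5.4 Conclusion

Combine (10) and (11), and account for the cap on the probabilities. For the original instance,
$$\mathrm{ALG}\ge0.591\cdot\mathrm{OPT}-\varepsilon(4n+|E|).$$
Take $\varepsilon=10^{-5}/(n+|E|)$. Since $\mathrm{OPT}>1/2$,
$$\mathrm{ALG}\ge0.59\cdot\mathrm{OPT}+4\cdot10^{-4}. \tag{12}$$
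This proves the competitive ratio.

## 6. Running time

We count arithmetic operations, exponentials and logarithms at unit cost. Lemma 5 computes $m$ in polynomial time. Each online step of Lemma 1 samples from $O(|E|^2)$ explicitly weighted subsets.

It remains to compute the activities and the initial sample. We use the standard maximum-entropy method [1, 12], and the spare constant in (12) absorbs its errors.

First set to zero every $m_{uv}<\varepsilon/n$. This preserves (2) and lowers the guarantee of Lemma 2 by at most $2\varepsilon n$. For the remaining pairs,
$$\lambda_{uv}=\frac{\mu(uv\in M)}{\mu(u,v\text{ are free})}\in[\varepsilon/n,\ 16], \tag{13}$$
where the upper bound follows from (4) and $1-m_u\ge1/8$. So the minimizer $z$ of the function $F$ in Lemma 2 lies in a known box of polynomial diameter.

Jerrum and Sinclair [9] sample from the Gibbs distribution on matchings within total variation distance $\delta$, in time polynomial in the graph size, the largest activity and $1/\delta$. The gradient of $F$ is the vector of Gibbs marginals minus $m$. It is bounded, and sampling estimates it to any inverse-polynomial accuracy. Projected gradient descent on the box therefore finds, with probability at least $1-\delta$, a point $z'$ with $F(z')-F(z)\le\delta$. This takes time polynomial in the graph size and $1/\delta$.

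The difference $F(z')-F(z)$ equals the relative entropy of $\mu$ with respect to the Gibbs distribution at $z'$. By Pinsker's inequality, the two distributions are within total variation distance $\sqrt\delta$. Both probabilities in (13) are at least $\varepsilon/(16n)$. So for small $\delta$, the computed activities have relative error $O(n\sqrt\delta/\varepsilon)$.

Each online step then differs from the exact step by $O(n\sqrt\delta/\varepsilon)$ in total variation. For a sufficiently small inverse-polynomial $\delta$, the whole run can be coupled to agree with the exact run except with probability $10^{-4}/n$. The total additional loss is at most $2\varepsilon n+10^{-4}<4\cdot10^{-4}$. By (12), the ratio remains at least 0.59. This completes the proof of the theorem. ∎
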